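\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ind}{{\mathbf 1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\DeclareMathOperator{\Var}{Var}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[First returns and heat kernels]{First returns and stability of heat kernels on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that, for simple random walk on any transient vertex-transitive graph, the probability of a first return at time $n$ is asymptotic to an explicit multiple of the probability of a return at time $n$. This proves a conjecture of Tang. The result follows from a strict form of supermultiplicativity for symmetric positive kernels which are invariant under a cocompact group. The same estimate gives the law of large numbers for the range of the random walk bridge. It also shows that compactly supported subcritical potentials change the heat kernel only by bounded factors, on all such graphs and on all transient regular coverings of closed manifolds.
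\end{abstract}
\maketitle

\section*{Introduction}

On a nonamenable or rapidly growing space one rarely knows the heat kernel up to constants. It may still be possible to compare it with closely related quantities. This note deals with two such comparisons for transient spaces with many symmetries:

\begin{itemize}
\item The probability $f_n$ of a first return at time $n$, compared with the probability $u_n$ of a return at time $n$.
\item The heat kernel with a compactly supported potential, compared with the free heat kernel.
\end{itemize}

In probability theory the first comparison is classical when a local limit theorem is available, since the results of Chover, Ney and Wainger \cite{CNW} then apply. This covers many walks on $\Z^d$ \cite{DK} and walks on hyperbolic groups \cite{Gou}. Tang \cite{Tang} conjectured that, on every transient transitive graph, $f_n$ and $u_n$ have the same order and that $f_n/u_n$ even tends to an explicit constant. He verified this in a number of examples. For graphs with a closed transitive nonunimodular group of automorphisms he proved the weaker bound $f_n\ge u_n/(cn^c)$. A related problem, proposed by Benjamini, Izkovsky and Kesten \cite{BIK} and solved by them in examples, is to find the first order size of the range of the bridge.

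In analysis the second comparison was raised by Fraas, Krej\v{c}i\v{r}\'ik and Pinchover \cite{FKP}, see also \cite{Pin}. The conjecture is that two subcritical operators which agree outside a compact set and have the same ground state energy have equivalent heat kernels. Ganguly and Pinchover \cite{GP} obtained such an equivalence under an additional pointwise hypothesis on the kernel, the $3k$-inequality.

\smallskip

We prove Tang's conjecture and determine the range of the bridge on all transient transitive graphs. We also prove the equivalence of heat kernels for potential perturbations of Laplacians with cocompact symmetry. (The conjecture for general operators is not addressed.) All three results come from one inequality, which for a random walk reads
\[
 u_k\,u_{n-k}\le C\,k^{-9/8}\,u_n\qquad(1\le k\le n/2).
\]
Without the factor $k^{-9/8}$ this is trivial. What matters is that the factor is summable and independent of $n$. We need no asymptotics of $u_n$, and no assumption on amenability, unimodularity or moments of the steps.

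\smallskip

One step of our proof resembles the argument by which Keller, Lenz, Vogt and Wojciechowski \cite{KLVW} show that every positive function detects the bottom of the spectrum. They compare two positive functions $f,g$ through the minorant $\min\{f,g\}$ and let the semigroup propagate the comparison. The loss in this step does not affect exponential rates. Here we use the geometric mean and keep track of its loss. This mean is related to the minimum by
\[
 \frac14\int_0^\infty\min\{f,\lambda g\}\,\lambda^{-3/2}\,d\lambda=\sqrt{fg},
\]
and for a positivity preserving $Q$ the loss $\sqrt{Qf\cdot Qg}-Q\sqrt{fg}$ measures how far $f/g$ is from being constant. We apply this to Green functions with two different poles. If the total loss is large, there are many closed paths. If it is small, the Green function hardly depends on its pole, and volume growth again produces many closed paths.

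Some ingredients have earlier sources. The loss in the geometric mean of two supersolutions is the Hardy weight of Devyver, Fraas and Pinchover \cite{DFP}. A triple sum of Green functions is compared with the cube of a double sum by Gou\"ezel and Lalley \cite{GL}, who use hyperbolic geometry. A qualitative forerunner of our inequality is the theorem of Guivarc'h on transience at the spectral radius, see \cite[Theorem~7.8]{Woe}. The renewal arguments follow the pattern of \cite{CNW}.

\smallskip

Section~\ref{Framework} states the inequality in a general setting and Section~\ref{Green} proves it. Random walks are treated in Section~\ref{Returns}, which ends with a counterexample on a group that is not finitely generated. Potentials are treated in Section~\ref{Potentials}, and Section~\ref{Examples} lists the manifolds and graphs to which this applies. An appendix contains a lemma from renewal theory.

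\section{Framework and basic result}\label{Framework}

We first fix a setting which contains both graphs and manifolds. We then state the basic inequality and reduce it to a bound on a single sequence.

\bigskip

Let $(X,d)$ be a metric space, where $d$ may take the value $\infty$. Let $m$ be a $\sigma$-finite Borel measure on $X$, with $dx$ short for $dm(x)$. Let $\Gamma$ be a group of measure preserving isometries, and fix $o\in X$. Closed balls are written $B(x,r)$. We assume:
\begin{itemize}
\item[(X1)] Two points at distance $r<\infty$ are joined by a chain of at most $r+1$ steps of length at most $1$.
\item[(X2)] Balls have finite measure, and every ball of radius $1$ meets every $\Gamma$-orbit.
\item[(X3)] There are $\nu>2$ and $c>0$ with $m(B(x,r))\ge c\,r^\nu$ for all $x\in X$ and $r\ge1$.
\end{itemize}
In particular, the measure of unit balls is bounded above and below.

Let $R$ be a selfadjoint contraction in $L^2(X,m)$, given by a measurable, symmetric, $\Gamma$-invariant kernel $\kappa\ge0$ with $\kappa(x,\cdot)\in L^2(X,m)$ for all $x$. Put $Q:=R^2$ and
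\[
 q_j(x,y):=\langle\kappa(x,\cdot),Q^{j-1}\kappa(y,\cdot)\rangle,\qquad \theta_j:=q_j(o,o)\qquad(j\ge1).
\]
The $q_j$ are non-negative, symmetric and invariant kernels of $Q^j$, and $q_{i+j}(x,y)=\int q_i(x,z)q_j(z,y)\,dz$ for all $x,y$. Our last assumption is a local Harnack inequality:
\begin{itemize}
\item[(H)] There is $C>0$ such that $q_1(x,y)\ge1/C$ and $q_j(x,b)\le C q_{j+1}(y,b)$ whenever $d(x,y)\le4$, $b\in X$ and $j\ge1$.
\end{itemize}
Below, $c$ and $C$ are positive constants which depend only on these data and may change from line to line. We write $f\asymp g$ for $cg\le f\le Cg$.

\begin{theorem}\label{basic}
Assume \textup{(X1)--(X3)} and \textup{(H)}, and let $\gamma:=3\nu/(2\nu+2)>1$. Then
\[
 \theta_k\,\theta_l\le C\,k^{-\gamma}\,\theta_{k+l}\qquad(1\le k\le l).
\]
\end{theorem}

\textbf{Remark.} The condition $\nu>2$ is needed to obtain an exponent $\gamma>1$. On $\Z^2$ one has $\theta_k^2/\theta_{2k}\asymp1/k$. We do not claim that $\gamma$ is optimal.

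\begin{lemma}\label{elementary}
\textup{(a)} The numbers $\zeta_n:=\theta_n/\theta_{n+1}$ are non-increasing in $n$ and at least $1$.

\textup{(b)} For all $x,y\in X$ and $j\ge1$ we have $q_j(x,x)\asymp\theta_j$ and $q_j(x,y)\le C\theta_j$.
\end{lemma}
\begin{proof}
(a) The $\theta_n$ are positive by (H). By the spectral theorem they are the moments of a finite measure on $[0,1]$. Hence they are non-increasing and log-convex.

(b) Choose $x'\in\Gamma o$ with $d(x,x')\le1$. Using (H) in both variables gives $q_j(x,x)\le Cq_{j+2}(x',x')\le C\theta_j$. In the same way, $\theta_j\le Cq_{j+2}(x,x)\le Cq_j(x,x)$. The off-diagonal bound follows by Cauchy--Schwarz.
\end{proof}

Put $a_n:=\zeta_n^{\,n}\theta_n$. For $k\le l$, part (a) gives
\[
 \frac{\theta_k\theta_l}{\theta_{k+l}}=\theta_k\,\zeta_l\cdots\zeta_{l+k-1}\le a_k .
\]
So Theorem~\ref{basic} follows from
\begin{equation}\label{goal}
 a_n\le C\,n^{-\gamma}\qquad(n\ge1).
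\end{equation}

\section{Truncated Green functions}\label{Green}

This section proves \eqref{goal}. We use Green functions at the parameter $\zeta_n$. This parameter may lie outside the disc of convergence, so the series are truncated before time $n$.

\bigskip

Fix $n\ge48$ and let $T:=\lfloor n/12\rfloor-1\ge n/24$. No constant will depend on $n$. Define
\[
 k_j:=\zeta_n^{\,j}q_j,\qquad w_j:=k_j(o,o),\qquad
 \Lambda:=1+\sum_{j=1}^nw_j,\qquad S:=\sum_{j=1}^njw_j ,
\]
and let $K$ be the integral operator with kernel $k_1$. Since $w_{j+1}/w_j=\zeta_n/\zeta_j$,
\begin{equation}\label{mono}
 w_j/\zeta_1\le w_{j+1}\le w_j\qquad(1\le j\le n).
\end{equation}
The truncated Green functions are
\[
 G_t:=\sum_{j=1}^tk_j,\qquad g_t(z,b):=\int k_1(z,y)G_t(y,b)\,dy=\sum_{j=2}^{t+1}k_j(z,b).
\]
As $\zeta_n\ge1$, assumption (H) gives
\begin{equation}\label{harnack}
 G_t(x,b)\le C g_t(y,b)\le CG_{t+1}(y,b)\qquad(d(x,y)\le4).
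\end{equation}
We also have
\begin{equation}\label{norms}
 \|G_t(x,\cdot)\|^2\asymp\|g_t(x,\cdot)\|^2\asymp S\qquad(x\in X,\ T\le t\le2T).
\end{equation}
Indeed, by Lemma~\ref{elementary}(b) and \eqref{mono}, both squared norms are comparable to $\sum_{i,j\le t}w_{i+j}$. This sum lies between $c\sum_{j\le T}jw_j$ and $S$. Finally, $\sum_{j\le T}jw_j\ge cS$, because $w_j$ is non-increasing for $j\le n$ and $T\ge n/24$.

\medskip

The first lemma concatenates paths.

\begin{lemma}\label{concat}
For $1\le s<n$, $t\ge1$ and $a,z,b\in X$,
\[
 G_s(a,z)\,G_t(z,b)\le C\Lambda\,G_{s+t+2}(a,b).
\]
\end{lemma}
\begin{proof}
Let $B:=B(z,1)$. Put $\phi_1:=k_1(a,\cdot)$ and $\phi_{i+1}(y):=\int_{X\setminus B}\phi_i(x)k_1(x,y)\,dx$. Decomposing at the first visit to $B$ gives
\[
 k_j(a,y)=\phi_j(y)+\sum_{i<j}\int_B\phi_i(x)\,k_{j-i}(x,y)\,dx\qquad(y\in X).
\]
Let $\Phi:=\sum_{i\le s+1}\int_B\phi_i(x)\,dx$. By \eqref{harnack}, the decomposition and Lemma~\ref{elementary}(b),
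\[
 G_s(a,z)\le C\int_BG_{s+1}(a,y)\,dy\le C\Lambda\Phi .
\]
The decomposition and \eqref{harnack} also give
\[
 G_{s+t+2}(a,b)\ge\sum_{i\le s+1}\int_B\phi_i(x)G_{t+1}(x,b)\,dx\ge c\,\Phi\,G_t(z,b).
\]
The two bounds together prove the lemma.
\end{proof}

We now introduce the loss mentioned in the introduction. For poles $b,b'\in X$ let
\begin{align*}
 h_t(x)&:=\sqrt{G_t(x,b)\,G_t(x,b')},\\
 D_t(z;b,b')&:=\sqrt{g_t(z,b)\,g_t(z,b')}-Kh_t(z).
\end{align*}
By Cauchy--Schwarz, $D_t\ge0$. Its weighted integral over the poles is
\[
 \Delta_t(z):=\iint g_t(z,b)^{3/2}\,g_t(z,b')^{3/2}\,D_t(z;b,b')\,db\,db' .
\]
This function is $\Gamma$-invariant. We bound it from above on average and from below at every point.

\begin{lemma}\label{upper}
We have
\[
 \sum_{s=1}^T\int k_s(o,z)\,G_T(o,z)\,\Delta_{2T-s}(z)\,dz\le C\Lambda^2\,nS .
\]
\end{lemma}
\begin{proof}
Since $G_{t+1}\ge g_t$, we have $h_{t+1}\ge Kh_t+D_t$. Iterate this from $t=2T$ down to $t=T$. With $G:=G_{4T+4}$ we obtain
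\begin{equation}\label{iterated}
 \sqrt{G(o,b)\,G(o,b')}\ge h_{2T+1}(o)\ge\sum_{s=1}^T\int k_s(o,z)\,D_{2T-s}(z;b,b')\,dz .
\end{equation}
For $t\le2T$ we have $g_t\le G_{2T+1}$. Hence Lemma~\ref{concat} gives, for every $z$,
\[
 G(o,b)\ge\frac c\Lambda\,G_T(o,z)\,g_t(z,b),\qquad
 G(b,b')\ge\frac c\Lambda\,g_t(z,b)\,g_t(z,b'),
\]
and the first bound also holds with $b'$ in place of $b$. Therefore
\[
 \sqrt{G(o,b)\,G(o,b')}\;G(b,b')\ge\frac c{\Lambda^2}\,G_T(o,z)\,g_t(z,b)^{3/2}g_t(z,b')^{3/2}.
\]
Multiply \eqref{iterated} by the left side of this inequality, use the inequality under the integral with $t=2T-s$, and integrate over $b$ and $b'$. The sum in the statement is then seen to be at most $C\Lambda^2$ times
\[
 \iint G(o,b)\,G(b,b')\,G(b',o)\,db\,db'=\sum_{i,j,l\le4T+4}w_{i+j+l}\le\sum_{j\le n}j^2w_j\le nS .
\]
Here we used $12(T+1)\le n$.
\end{proof}

\begin{lemma}\label{lower}
For all $z\in X$ and $T\le t\le2T$,
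\[
 \Delta_t(z)\ge c\,S^2\,(S/n^2)^{2/\nu}.
\]
\end{lemma}
\begin{proof}
Write $G^y:=G_t(y,\cdot)$ and $g^z:=g_t(z,\cdot)$. A hat denotes normalization in $L^2(X,m)$.

\smallskip

\textit{Step 1: The loss is a variance.} Give $X$ the probability measure $\widehat g^{\,z}(b)^2\,db$ and consider the random variables $Y_y:=G^y/g^z$. By the definition of $g_t$ we have $\int k_1(z,y)Y_y\,dy=1$. Hence
\begin{align*}
 \Delta_t(z)&=\|g^z\|^4\Bigl(1-\int k_1(z,y)\bigl(\EE\sqrt{Y_y}\bigr)^2dy\Bigr)\\
 &=\|g^z\|^4\int k_1(z,y)\Var\sqrt{Y_y}\;dy .
\end{align*}
Let $d(y,z)\le4$. Then $k_1(z,y)\ge c$, and $G^y\le Cg^z$ by \eqref{harnack}. So $Y_y\le C$, and
\[
 C\Var\sqrt{Y_y}\ge\Var Y_y=\frac{\|G^y-(\EE Y_y)\,g^z\|^2}{\|g^z\|^2}.
\]
For non-zero vectors $v,v'$ and $\lambda\ge0$ one has $\|\widehat v-\widehat v'\|\le2\|v-\lambda v'\|/\|v\|$. With \eqref{norms} we conclude that
\begin{equation}\label{variance}
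 \Delta_t(z)\ge c\,S^2\int_{B(z,4)}\|\widehat G^{\,y}-\widehat g^{\,z}\|^2\,dy .
\end{equation}

\textit{Step 2: A small loss makes $\widehat g$ almost constant along the orbit.} Let $z_1,z_2\in\Gamma z$ with $d(z_1,z_2)\le3$. Then $B(z_1,1)\subseteq B(z_2,4)$ and $\Delta_t(z_i)=\Delta_t(z)$. Apply \eqref{variance} at $z_1$ and at $z_2$, and average the triangle inequality over $y\in B(z_1,1)$. This gives
\[
 \|\widehat g^{\,z_1}-\widehat g^{\,z_2}\|^2\le\eta,\qquad\text{where }\eta:=C_0\,\Delta_t(z)/S^2
\]
with a constant $C_0$. By (X1) and (X2), every $z'\in\Gamma z$ with $d(z,z')\le r+1$ is joined to $z$ by a chain in $\Gamma z$ of at most $r+2$ steps of length at most $3$. So $(r+2)\sqrt\eta\le1$ implies
\[
 \langle g^z,g^{z'}\rangle\ge\tfrac12\|g^z\|\,\|g^{z'}\|\ge cS .
\]

\textit{Step 3: Volume growth.} Assume $(r+2)\sqrt\eta\le1$. For $x\in B(z,r)$ choose $z'\in\Gamma z$ with $d(x,z')\le1$. By \eqref{harnack} we have $g^{z'}\le CG_{t+2}(x,\cdot)$, so that
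\[
 \langle G_{t+2}(z,\cdot),G_{t+2}(x,\cdot)\rangle\ge cS .
\]
Square this and integrate over $x\in B(z,r)$. Since $4(t+2)\le n$,
\[
 cS^2\,m(B(z,r))\le\sum_{i_1,\dots,i_4\le t+2}k_{i_1+\dots+i_4}(z,z)\le C\sum_{j\le n}j^3w_j\le Cn^2S .
\]
By (X3) this excludes $\eta=0$. If $0<\eta\le1/36$, we may take $r=\frac12\eta^{-1/2}$, and (X3) gives $\eta\ge c(S/n^2)^{2/\nu}$. If $\eta>1/36$, the same bound holds because $S\le w_1n^2\le\zeta_1\theta_1n^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{basic}]
Insert Lemma~\ref{lower} into Lemma~\ref{upper}, and note that
\[
 \sum_{s=1}^T\int k_s(o,z)G_T(o,z)\,dz=\|G_T(o,\cdot)\|^2\ge cS .
\]
We get $S^3(S/n^2)^{2/\nu}\le C\Lambda^2nS$, that is,
\[
 (S/n^2)^{2+2/\nu}\le C\Lambda^2n^{-3}.
\]
By \eqref{mono}, $a_n=w_n\le2S/n^2$. For $j\le n$ we have $w_j\le a_j$, since $\zeta_n\le\zeta_j$. Hence $\Lambda\le A_n:=1+\sum_{j\le n}a_j$, and
\[
 a_n\le C\,A_n^{\nu/(\nu+1)}\,n^{-\gamma}.
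\]
After enlarging $C$ this holds for $n<48$ as well. As $\gamma>1$ and $A_n$ is increasing, summation gives $A_n\le CA_n^{\nu/(\nu+1)}$. So $(A_n)$ is bounded, and \eqref{goal} follows.
\end{proof}

\section{First returns}\label{Returns}

We now turn to random walks in discrete time and prove Tang's conjecture.

\bigskip

Let $X$ be a connected, locally finite graph on which simple random walk is transient, and let $\Gamma$ be a transitive group of automorphisms. We use the following consequence of the theorems of Gromov and Trofimov \cite[Theorems~5.11 and~5.13]{Woe}:
\begin{equation}\label{cubic}
 \text{in such a graph, balls of radius $r\ge1$ have at least $cr^3$ vertices.}
\end{equation}
Let $P$ be a symmetric, $\Gamma$-invariant stochastic matrix with $P(x,y)>0$ for adjacent $x,y$. The main example is simple random walk, but jumps of arbitrary length are allowed. Let $(Z_n)$ be the walk started at $o$, and put
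\[
 u_n:=\PP(Z_n=o),\qquad f_n:=\PP(Z_n=o,\ Z_j\ne o\text{ for }0<j<n),
\]
with $f_0:=0$. Let $\rho:=\|P\|$ be the spectral radius and
\[
 F:=\sum_{n\ge1}f_n\rho^{-n}.
\]
The period $\mathsf p$ is $2$ if $u_n=0$ for all odd $n$, and $1$ otherwise. All limits in $n$ are taken along multiples of $\mathsf p$.

\begin{lemma}\label{walk}
\textup{(a)} We have $u_{n+\mathsf p}/u_n\to\rho^{\mathsf p}$.

\textup{(b)} For $0\le k\le n/2$ we have $u_ku_{n-k}\le C(1+k)^{-9/8}u_n$.
\end{lemma}
\begin{proof}
(a) This is well known, and we include the short argument. Since $P$ has non-negative entries, $\rho$ is the top of its spectrum. By \cite[Corollary~2.3]{KLVW}, applied to $I-P$, it belongs to the support of the spectral measure of $\ind_{\{o\}}$. The $u_n$ are the moments of this measure. This proves the claim if $\mathsf p=2$. If $\mathsf p=1$, take an odd $j$ with $u_j>0$. The matrix $P^j-u_jI$ has non-negative entries, so
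\[
 \langle f,(P^j-u_j)f\rangle\ge-\langle|f|,(P^j-u_j)|f|\rangle\ge-(\rho^j-u_j)\|f\|^2 .
\]
Thus $-\rho$ is not in the spectrum, and the claim follows again.

(b) Join two vertices if they have a common neighbour, and let $d$ be the path metric of this new graph. Let $m$ be the counting measure. Then (X1) and (X2) hold. Every vertex at original distance at most $2r$ from $x$ lies in, or is adjacent to, the $d$-ball of integer radius $r$ about $x$. So \eqref{cubic} gives (X3) with $\nu=3$.

Take $R=P^4$. The entries of $P$ on edges are bounded below, so $q_1(x,y)=P^8(x,y)\ge c$ if $d(x,y)\le4$. Together with $q_{j+1}(y,b)\ge q_1(y,x)q_j(x,b)$ this gives (H). Theorem~\ref{basic} now proves the claim when $k$ and $n$ are multiples of $8$.

In general $u_ku_{n-k}\le u_n$, so we may assume that $k\ge8$, that $n$ is large and that $u_n>0$. Round $k$ and $n-k$ down to multiples $k',l'$ of $8$. By the spectral theorem, $u_k\le u_{k'}$ and $u_{n-k}\le u_{l'}$. By (a), $u_{k'+l'}\le Cu_n$. The claim follows.
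\end{proof}

\begin{theorem}\label{first}
Let $X$ and $P$ be as above. Then $F<1$ and
\[
 \lim_{n\to\infty}\frac{f_n}{u_n}=(1-F)^2=\Bigl(\sum_{k\ge0}u_k\rho^{-k}\Bigr)^{-2}.
\]
\end{theorem}
\begin{proof}
Put $\bar u_k:=u_k\rho^{-k}$ and $\bar f_k:=f_k\rho^{-k}$. Letting $n\to\infty$ in Lemma~\ref{walk} shows that $\bar u$ is summable, and hence so is $\bar f\le\bar u$. The renewal equation reads $(\delta_0-\bar f)*\bar u=\delta_0$. Thus $(1-F)\sum_k\bar u_k=1$, and in particular $F<1$.

Let $x_n:=f_n/u_n\in[0,1]$. For large $n$ the renewal equation can be written as
\[
 1=\sum_{1\le k\le n/2}\frac{f_ku_{n-k}}{u_n}+\sum_{0\le j<n/2}x_{n-j}\,\frac{u_ju_{n-j}}{u_n},
\]
where only multiples of $\mathsf p$ contribute. Every sequence of times tending to infinity has a subsequence $(n_l)$ such that $x_{n_l+i}$ converges to some $y_i$ for each $i\in\mathsf p\Z$. By Lemma~\ref{walk}, dominated convergence applies to both sums. It gives
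\[
 \sum_{j\ge0}\bar u_j\,y_{i-j}=1-F\qquad(i\in\mathsf p\Z).
\]
The sequence $y$ is bounded, so we may convolve with $\delta_0-\bar f$. This yields $y_i=(1-F)^2$ for all $i$. The limit does not depend on the subsequence, and the theorem is proved.
\end{proof}

The same estimate answers the question of \cite{BIK} on the size of the range for all transient transitive graphs.

\begin{theorem}\label{range}
Let $X$ and $P$ be as above, and let $N_n$ be the number of distinct vertices among $Z_1,\dots,Z_n$. Then
\[
 \EE\Bigl(\,\Bigl|\frac{N_n}{n}-(1-F)\Bigr|\ \Bigm|\ Z_n=o\Bigr)\to0\qquad(n\to\infty).
\]
\end{theorem}
\begin{proof}
All probabilities are conditional on $Z_n=o$. For $t,k\ge1$ with $t+k\le n$, let $E_{t,k}$ be the event that the first return to $Z_t$ after time $t$ occurs at time $t+k$. Then $n-N_n=\sum_{t,k}\ind_{E_{t,k}}$. Deleting loops and using transitivity gives
\[
 \PP(E_{t,k})=\frac{f_ku_{n-k}}{u_n},\qquad
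 \PP(E_{t,k}\cap E_{t',k'})=\frac{f_kf_{k'}u_{n-k-k'}}{u_n}\quad(t+k\le t').
\]
Fix $M\in\N$. By Lemma~\ref{walk}(b), the terms with $k>M$ have total expectation
\[
 \sum_{M<k<n}(n-k)\frac{f_ku_{n-k}}{u_n}\le Cn\sum_{k>M}k^{-9/8}+C\sum_{1\le j\le n/2}j^{-1/8}
 \le Cn\bigl(M^{-1/8}+n^{-1/8}\bigr).
\]
Let $W_t:=\sum_{k\le M}\ind_{E_{t,k}}\in\{0,1\}$ and $F_M:=\sum_{k\le M}f_k\rho^{-k}$. By Lemma~\ref{walk}(a), $\EE W_t\to F_M$ and $\EE W_tW_{t'}\to F_M^2$, uniformly in $t+M\le t'\le n-M$. Hence $\frac1n\sum_tW_t-F_M$ tends to zero in mean square. Now let $M\to\infty$.
\end{proof}

\textbf{Remarks.} (a) For simple random walk, Theorem~\ref{first} is the conjecture of \cite{Tang}.

(b) Both theorems apply to every symmetric random walk with generating support on a finitely generated group which is not virtually $\Z^d$ with $d\le2$. One uses the Cayley graph of a finite generating subset of the support. Transient walks with heavy tails on the excluded groups are not covered.

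\medskip

Symmetry and transience alone do not suffice. The following example shows that the underlying locally finite graph is needed.

\begin{example}
Let $H_1\subset H_2\subset\dots$ be finite subgroups exhausting $\bigoplus_\N\Z/2\Z$, with $|H_j|\ge4^j$. At each step choose an index $j$ with probability $2^{-j}$ and add a uniform element of $H_j$. If the largest of the first $n$ indices is $j$, then $Z_n$ is uniform on $H_j$. Hence $u_n\le\sum_j(1-2^{-j})^n/|H_j|$ for $n\ge1$, and the walk is transient.

Let $u_n^{(j)}$ and $f_n^{(j)}$ be the contributions to $u_n$ and $f_n$ of the event that the first $n$ indices are at most $j$. They depend only on $H_1,\dots,H_j$. Conditionally on this event we have an irreducible aperiodic walk on a finite group. So there is $n_j\ge j$ with $f^{(j)}_{n_j}\le u^{(j)}_{n_j}/j$. Choose the groups inductively such that also $|H_{j+1}|\ge j/u^{(j)}_{n_j}$. Then
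\[
 f_{n_j}\le f_{n_j}^{(j)}+|H_{j+1}|^{-1}\le 2u_{n_j}/j ,
\]
and $\liminf f_n/u_n=0$.
\end{example}

\section{Compactly supported potentials}\label{Potentials}

In this section we pass to continuous time and treat the second comparison of the introduction.

\bigskip

Let $X$ be a connected Riemannian manifold or a connected locally finite graph, and assume (X1)--(X3). Let $L\ge0$ be a selfadjoint operator with $E_0:=\inf\sigma(L)$. We assume:
\begin{itemize}
\item[(S1)] The semigroup $e^{-tL}$ has a continuous, strictly positive, symmetric and $\Gamma$-invariant kernel $p_t$. It is the transition density of a right-continuous strong Markov process $(Z_t)$.
\item[(S2)] For every $r$ there is $C_r$ such that $p_t(x,b)\le C_r\,p_{t+1}(y,b)$ whenever $t\ge1$, $d(x,y)\le r$ and $b\in X$.
\item[(S3)] For bounded measurable $V$, the semigroup $e^{-t(L+V)}$ has a continuous kernel $p_t^V$, given by the Feynman--Kac formula.
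\end{itemize}
Then (H) holds for $R=e^{-L/2}$; the lower bound on $p_1$ follows from (S1) and cocompactness. The assumptions are checked in Section~\ref{Examples}. Constants may now depend on $V$.

\begin{theorem}\label{potential}
Let $V\colon X\to\R$ be bounded and measurable with compact support. The following assertions are equivalent:
\begin{itemize}
\item[(i)] $L+V-E_0$ is subcritical, that is, $\int_1^\infty e^{tE_0}p^V_t(o,o)\,dt<\infty$.
\item[(ii)] $p_t^V(x,y)\asymp p_t(x,y)$, uniformly in $t>0$ and $x,y\in X$.
\end{itemize}
In particular, \textup{(ii)} holds whenever $V\ge0$.
\end{theorem}
\begin{proof}
A bar denotes multiplication of a kernel by $e^{tE_0}$. The function $\alpha(t):=\bar p_{t+1}(o,o)$, $t\ge0$, is non-increasing and log-convex. By \cite[Theorem~3.1(b)]{KLVW} we have $t^{-1}\log\alpha(t)\to0$. Hence
\begin{equation}\label{long}
 \alpha(t-s)/\alpha(t)\to1\qquad(t\to\infty)
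\end{equation}
for each $s$. In particular, $\alpha(t)\le C\alpha(t+1)$. Theorem~\ref{basic} and rounding to integers give
\begin{equation}\label{subexp}
 \alpha(s)\alpha(t-s)\le C(1+s)^{-\gamma}\alpha(t)\qquad(0\le s\le t/2).
\end{equation}
Letting $t\to\infty$ shows that $\alpha$ is integrable. So (ii) implies (i), and (i) holds if $V\ge0$. We now assume (i).

\smallskip

\textit{Step 1: Localization.} Let $B$ be a closed ball about $o$ of radius at least $1$ which contains the support of $V$. Put
\[
 \calA(t):=\ind_Be^{-t(L-E_0)}\ind_B,\qquad\calB(t):=\ind_Be^{-t(L+V-E_0)}\ind_B,
\]
and $\beta(t):=\|\calB(t)\|$. By (S3),
\begin{equation}\label{short}
 e^{-t\|V\|_\infty}p_t\le p_t^V\le e^{t\|V\|_\infty}p_t .
\end{equation}
With (S2) this gives $p_1^V(x,\cdot)\le Cp_2^V(y,\cdot)$ for $x,y\in B$. By the semigroup property and symmetry, $p_t^V(x,y)\le Cp^V_{t+2}(x',y')$ for $t\ge1$ and all $x,y,x',y'\in B$. Consequently,
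\begin{equation}\label{compare}
 \beta(t)\le C\bar p^V_{t+2}(o,o),\qquad\bar p_t^V(x,y)\le C\beta(t+2)\qquad(t\ge1,\ x,y\in B).
\end{equation}
So (i) is equivalent to the integrability of $\beta$. The case $V=0$ gives $\|\calA(t)\|\le C\alpha(t)$ for $t\ge0$, and $\bar p_t\ge c\alpha(t)$ on $B\times B$ for $t\ge3$.

\smallskip

\textit{Step 2: The upper bound on $B\times B$.} Let $*$ be convolution in time, with unit $\delta$. The two Duhamel formulas state that
\[
 (\delta+\calA V)*\calB=\calA,\qquad(\delta-\calB V)*(\delta+\calA V)=\delta .
\]
Let $\calB_M:=\ind_{[0,M]}\calB$ and define $\calC$ by $\delta+\calC=(\delta-\calB_MV)*(\delta+\calA V)$. Then
\[
 \calC=(\calB-\calB_M)V*(\delta+\calA V)=\calA V-\calB_MV-\calB_MV*\calA V .
\]
By the first expression we can fix $M$ such that $\int_0^\infty\|\calC(t)\|\,dt\le1/8$. By the second, $\|\calC(t)\|\le C\alpha(t)$. Moreover,
\[
 \calB+\calC*\calB=\calA-\calB_MV*\calA ,
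\]
so $\beta\le\|\calC\|*\beta+C\alpha$. Lemma~\ref{renewal} of the appendix gives $\beta\le C\alpha$. By Step~1 for $t\ge3$, and by \eqref{short} for $t\le3$, there is $C_1\ge1$ with $p_t^V\le C_1p_t$ on $B\times B$ for all $t>0$.

\smallskip

\textit{Step 3: The upper bound everywhere.} Let $\tau$ be the entrance time of $B$. For bounded $f\ge0$ the strong Markov property gives
\[
 e^{-t(L+V)}f(x)=\EE^x\bigl[f(Z_t);\,\tau\ge t\bigr]+\EE^x\bigl[e^{-(t-\tau)(L+V)}f(Z_\tau);\,\tau<t\bigr],
\]
and the same identity holds for $V=0$. For $f$ supported in $B$, Step~2 therefore yields $e^{-t(L+V)}f\le C_1e^{-tL}f$. By continuity, $p_t^V\le C_1p_t$ on $X\times B$, and by symmetry on $B\times X$. Repeating the argument with arbitrary $f\ge0$ gives this bound on $X\times X$.

\smallskip

\textit{Step 4: The lower bound.} Let $\beta_\eps$ be defined like $\beta$ for the potential $-\eps V$. Duhamel's formula gives $\beta_\eps\le C\alpha+C\eps\,\alpha*\beta_\eps$. So $\beta_\eps$ is integrable for small $\eps>0$. Thus $-\eps V$ satisfies (i), and $p_t^{-\eps V}\le Cp_t$ by Step~3. H\"older's inequality in the Feynman--Kac formula gives
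\[
 p_t\le\bigl(p_t^V\bigr)^{\eps/(1+\eps)}\bigl(p_t^{-\eps V}\bigr)^{1/(1+\eps)}.
\]
Hence $p_t^V\ge C^{-1/\eps}p_t$, which proves (ii).
\end{proof}

\section{Examples}\label{Examples}

We describe two classes of spaces which satisfy the assumptions of Section~\ref{Potentials}.

\subsection{Manifolds with cocompact symmetry}
Let $X$ be a connected Riemannian manifold on which a group $\Gamma$ of isometries acts cocompactly. Let $m$ be the Riemannian measure and $L$ the non-negative Laplace--Beltrami operator. Then $X$ is complete and its Ricci curvature is bounded below. Dividing the distance by a constant, we obtain (X1) and (X2). Properties (S1) and (S3) are standard, with $(Z_t)$ Brownian motion. Property (S2) is the parabolic Harnack inequality of Li and Yau \cite{LY}.

If $X$ is a regular covering of a closed manifold, its volume growth is that of a Cayley graph of the deck group. By the results quoted for \eqref{cubic}, this growth is either at least cubic or at most quadratic. In the second case Brownian motion is recurrent.

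\begin{coro}
Let $X$ be a transient regular covering of a closed manifold or, more generally, a connected manifold with a cocompact group of isometries which satisfies \textup{(X3)}. Let $V$ be bounded and measurable with compact support. Then $p_t^V\asymp p_t$ on $(0,\infty)\times X\times X$ if and only if $L+V-E_0$ is subcritical.
\end{coro}

\subsection{Laplacians on transitive graphs}
Let $X$ and $P$ be as in Section~\ref{Returns}, with the graph distance and the counting measure. Put $L:=I-P$, so that $E_0=1-\rho$. Properties (X1) and (X2) are clear, and (X3) is \eqref{cubic}. The process in (S1) and (S3) is the walk with jump rate one. Finally, (S2) follows from $p_{t+1}(y,b)\ge p_1(y,x)p_t(x,b)$.

\begin{coro}
Let $X$ be a connected, locally finite, transient transitive graph, let $L=I-P$ be as above, and let $V$ be finitely supported. Then $p_t^V\asymp p_t$ on $(0,\infty)\times X\times X$ if and only if $L+V-E_0$ is subcritical.
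\end{coro}

\appendix
\section{A renewal inequality}

The following lemma is of a standard type in the theory of subexponential distributions, compare \cite{CNW}. We prove it in the form used above.

\begin{lemma}\label{renewal}
Let $\alpha\colon[0,\infty)\to(0,\infty)$ be non-increasing and satisfy \eqref{long} and \eqref{subexp} with $\gamma>1$. Let $\beta,\omega\ge0$ be measurable and locally bounded, and assume
\[
 \omega\le C\alpha,\qquad\int_0^\infty\omega(t)\,dt\le\frac18,\qquad\beta\le\omega*\beta+C\alpha .
\]
Then $\beta/\alpha$ is bounded.
\end{lemma}
\begin{proof}
By \eqref{subexp} there is $N$ such that $\int_N^{t-N}\omega(s)\alpha(t-s)\,ds\le\alpha(t)/4$ for all $t\ge2N$. By \eqref{long} there is $t_0\ge2N$ with $\alpha(t-N)\le2\alpha(t)$ for $t\ge t_0$. Put $M(t):=\sup_{s\le t}\beta(s)/\alpha(s)$, which is finite. For $t\ge t_0$, splitting the convolution at $N$ and $t-N$ gives
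\[
 (\omega*\beta)(t)\le\Bigl(\frac28+\frac14\Bigr)M(t)\,\alpha(t)+2C\alpha(t)\int_0^N\beta(s)\,ds .
\]
Hence $M(t)\le M(t_0)+\frac12M(t)+C'$ with $C'$ independent of $t$. So $M$ is bounded.
\end{proof}

\end{document}
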